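\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Uniqueness of Menger compacta in unstable dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
There are three classical constructions of an $n$-dimensional Menger compactum in $\mathbb{R}^m$, due to Menger, Lefschetz and Bestvina. For $m\geq 2n+1$ they give the same space by Bestvina's characterization theorem. We prove that they also give the same space in all the remaining cases $n<m\leq 2n$, even up to a homeomorphism of the ambient sphere. Likewise, the compactum built in a compact PL $m$-manifold does not depend on the triangulation.

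The proof rests on an absorption theorem: whatever handles of index at most $m-n-1$ are drilled out of a stage of one of the constructions, a later stage of the same construction can be obtained from the result by further drilling, with arbitrarily good control.
\end{abstract}

\section{Introduction}

Our aim is to answer the following

\begin{question}\label{Q1}
Let $n<m\leq 2n$. Do the constructions of Menger, Lefschetz and Bestvina give the same $n$-dimensional compactum in $\mathbb{R}^m$?
\end{question}

Menger \cite{menger} defined the compactum $M^m_n$ in 1926 by means of cubes. In 1931 Lefschetz \cite{lefschetz} used simplices instead, and Bestvina \cite{bestvina} worked with dual skeleta; see \cite[Section 4.1]{chigogidze} for an account of the constructions. For $m\geq 2n+1$ their equivalence follows from the characterization theorems of Anderson \cite{anderson} ($n=1$) and Bestvina \cite{bestvina} (all $n$). For $m=n+1$ there are the characterizations of Whyburn \cite{whyburn} and Cannon \cite{cannon}.

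As far as we know, no case with $n+2\leq m\leq 2n$ has been settled, the first being $n=2$, $m=4$. Bestvina's theorem does not apply there, since the space it characterizes does not embed in $\mathbb{R}^{2n}$. The principal result in this range is the theorem of \v{S}tan'ko \cite{stanko} that $M^m_n$ contains a copy of every $n$-dimensional compact subset of $\mathbb{R}^m$. The related problem of characterizing the N\"obeling spaces in these dimensions is discussed in \cite{nagorko}.

We show that the answer to Question \ref{Q1} is always yes. Let us recall the constructions.

\begin{definition}\label{D1}
Each construction produces a sequence $N_0\supseteq N_1\supseteq\dots$ of $m$-dimensional complexes, and its {\it result} is $\bigcap_i N_i$.
\begin{enumerate}
\item[(M)] Fix integers $p_i\geq 3$ and put $N_0=[0,1]^m$. Cut every cube of $N_i$ into $p_i^m$ equal cubes. Those which meet the $n$-skeleton of $N_i$ form $N_{i+1}$.
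\item[(L)] Let $N_0$ be a triangulated compact PL $m$-manifold. The $m$-simplices of the second barycentric subdivision of $N_i$ which meet the $n$-skeleton of $N_i$ form $N_{i+1}$.
\item[(B)] Proceed as in (L), but use the dual $n$-skeleton. This is the subcomplex of the first barycentric subdivision spanned by the barycenters of simplices of dimension at least $m-n$.
\end{enumerate}
\end{definition}

The usual choice in (M) is $p_i=3$; a growing sequence is used in \cite{engelking}. The compacta of Lefschetz and Bestvina are the results of (L) and (B) for a PL ball $N_0$.

Section \ref{A} contains the geometric lemmas. In Section \ref{B} we deduce from them the absorption theorem (Theorem \ref{BT1}), which is the core of the paper. The uniqueness theorem and the answer to Question \ref{Q1} (Corollary \ref{CC1}) are in Section \ref{C}. The back-and-forth argument used there is of the kind introduced for inverse limits by Mioduszewski \cite{mioduszewski}. Absorption plays the role that the projective extension property has in the treatment of the Menger curve by Panagiotopoulos and Solecki \cite{ps}.

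\section{Preliminaries}

The following notation is fixed throughout.

\begin{itemize}
\item $n<m\leq 2n$ and $k=m-n-1$. Thus $k\geq 0$ and $2k+2\leq m$.

\item $\Sigma$ is a closed PL $m$-manifold, realized as a polyhedron in a Euclidean space, with the induced metric $d$. For (M) we take $\Sigma=S^m=\partial[0,1]^{m+1}$ and regard $[0,1]^m$ as a facet. For (L) and (B) the complex $N_0$ is a subcomplex of a PL triangulation of $\Sigma$.

\item For maps $f,g:\Sigma\to\Sigma$ we write $d(f,g)$ for the uniform distance and put $\|f\|=d(f,\mathrm{id})$. Note that $\|fg\|\leq\|f\|+\|g\|$.

\item A {\it body} is a compact $m$-dimensional PL submanifold of $\Sigma$. For a body $A$ and a set $H$ we put $A\ominus H=\overline{A\setminus H}$.

\item A {\it proper $j$-disk} in $A$ is a PL $j$-ball $D\subseteq A$ with $D\cap\partial A=\partial D$. So a proper $0$-disk is an interior point. A {\it half-ball} is a PL $m$-ball $Q\subseteq A$ such that $Q\cap\partial A$ is an $(m-1)$-ball. A set lies {\it inside} $Q$ if it lies in the interior of $Q$ relative to $A$.

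\item Regular neighborhoods in $A$ are assumed to meet $\partial A$ regularly.

\item $O(\delta)$ denotes a quantity bounded by $C\delta$, where $C$ depends only on $m$.
\end{itemize}

We use general position and regular neighborhoods as in \cite{hudson,rs}. In particular, we need the following standard facts.

\begin{proposition}\label{P1}
Let $D$ and $D'$ be proper $j$-disks in a body $A$, where $j\leq k$, and let $Q$ be a half-ball in $A$.
\begin{enumerate}
\item[(1)] If $H$ and $H'$ are regular neighborhoods of $D$ in $A$, then some PL homeomorphism of $\Sigma$ preserves $A$ and takes $H$ onto $H'$.
\item[(2)] If $D$ and $D'$ lie inside $Q$, then some PL homeomorphism of $\Sigma$ preserves $A$ and $Q$ and takes $D$ onto $D'$.
\item[(3)] Some PL homeomorphism of $\Sigma$ takes $A$ onto $A\ominus Q$.
\end{enumerate}
The homeomorphism can be supported in any given neighborhood of $H\cup H'$ in (1), and of $Q$ in (2) and (3).
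\end{proposition}

Here (1) and (3) are instances of the uniqueness of regular neighborhoods. Statement (2) is unknotting in the range $2j+2\leq m$, applied first to the boundaries of the disks and then relative to the boundaries. Isotopies of $A$ are extended to $\Sigma$ through a thin outer collar.

\section{Drilling tunnels in manifolds}\label{A}

Put $I=[-1,1]$ and $J=[-2,2]$, and let $|y|$ denote the maximum norm.

\begin{definition}
A {\it tunnel of index $j$} in a body $A$, where $0\leq j\leq k$, is a PL embedding $\varphi:J^j\times J^{m-j}\to\Sigma$ with $\varphi^{-1}[A]=I^j\times J^{m-j}$. We use the following terms:
\begin{itemize}
\item $\varphi[J^m]$ is the {\it support} and $\varphi[J^j\times\{0\}]$ is the {\it axis};
\item $\varphi[I^m]$ is the {\it hole} and $\varphi[I^j\times\{0\}]$ is the {\it core};
\item $A-\varphi$ is the body $A\ominus\varphi[I^m]$.
\end{itemize}
\end{definition}

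The core is a proper $j$-disk and the hole is a regular neighborhood of it.

To every tunnel we attach a map which closes it. For each $j$ fix a PL homeomorphism $\sigma$ of $J^j\times J^{m-j}$ which is the identity on the boundary, preserves the first coordinate $x\in J^j$, and satisfies $\sigma(x,y)=(x,y/2)$ on $I^m$. Consider the thinner tunnels $\varphi^s(x,y)=\varphi(x,2^{-s}y)$. Let $\sigma_s$ be $\varphi^s\sigma(\varphi^s)^{-1}$, extended by the identity to $\Sigma$. It preserves $A$ and takes $A-\varphi^s$ onto $A-\varphi^{s+1}$. Since $\varphi$ is Lipschitz, $\sum_s\|\sigma_s\|<\infty$. Hence the PL homeomorphisms $\theta^s_\varphi=\sigma_{s-1}\cdots\sigma_0$ converge uniformly to a map $q_\varphi:\Sigma\to\Sigma$. The following properties are immediate:
\begin{enumerate}
\item[(Q1)] $q_\varphi$ is the identity off the support, and it maps both the support and $A$ into themselves;
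\item[(Q2)] $\theta^s_\varphi[A-\varphi]=A-\varphi^s$ and $q_\varphi=q_{\varphi^s}\theta^s_\varphi$;
\item[(Q3)] $\|q_{\varphi^s}\|\to 0$ as $s\to\infty$;
\item[(Q4)] $q_{h\varphi}=hq_\varphi h^{-1}$ for every PL homeomorphism $h$ of $\Sigma$.
\end{enumerate}

A {\it system of tunnels} is a finite family $\varphi=(\varphi_a)$ of tunnels of the same index with pairwise disjoint supports. For a system, $A-\varphi$, $\varphi^s$, $\theta^s_\varphi$ and $q_\varphi$ are defined by treating all its members simultaneously. Properties (Q1--Q4) remain true.

\begin{definition}
An {\it elementary drilling} from a body $B$ to a body $A$ is either
\begin{enumerate}
\item[(a)] a PL homeomorphism of $\Sigma$ taking $B$ onto $A$, or
\item[(b)] the map $q_\varphi$, where $\varphi$ is a tunnel in $A$ and $B=A-\varphi$.
\end{enumerate}
A {\it drilling} $f:B\rightsquigarrow A$ is the composition of a finite chain of elementary drillings leading from $B$ to $A$.
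\end{definition}

Thus a drilling is a continuous map of the whole of $\Sigma$, and $f[B]\subseteq A$. Our first lemma says that tunnels can be pulled back along drillings.

\begin{lemma}\label{AL1}
Let $f:A\rightsquigarrow X$ be a drilling, $\varphi=(\varphi_a)$ a system of tunnels in $X$, $U_a$ an open neighborhood of the support of $\varphi_a$, and $\varepsilon>0$. Then there are a system $\varphi'=(\varphi'_a)$ in $A$ of the same index and a drilling $f':A-\varphi'\rightsquigarrow X-\varphi$ such that
\begin{enumerate}
\item[(1)] the support of $\varphi'_a$ lies in $f^{-1}[U_a]$;
\item[(2)] $d(q_\varphi f',fq_{\varphi'})<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the lemma holds for $f_1$ and $f_2$, then it holds for $f_1f_2$. Indeed, apply it first to $f_1$, and then to $f_2$ with the neighborhoods $f_1^{-1}[U_a]$ and with a tolerance given by the uniform continuity of $f_1$. So we may suppose that $f$ is elementary. If $f$ is a homeomorphism, take $\varphi'=f^{-1}\varphi$ and $f'=f$.

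Now let $A=X-\psi$ and $f=q_\psi$. The axes of tunnels have dimension at most $k$, and they meet $\partial X$ in dimension at most $k-1$. Apply general position first in $\partial X$ and then off $\partial X$. This gives a PL homeomorphism $\eta$ of $\Sigma$, as close to the identity as we wish, such that $\eta[X]=X$ and the axes of all $\eta\varphi_a$ miss the axis of $\psi$.

For large $s$ the support of each member $\chi_a$ of the system $\chi=\eta\varphi^s$ lies in $U_a$ and misses the support of $\psi^s$. Then $\chi$ is a system in $X-\psi^s$, and $\psi^s$ is a tunnel in $X-\chi$. Write $\theta=\theta^s_\psi$ and put
$$\varphi'=\theta^{-1}\chi,\qquad f'=(\theta^s_\varphi)^{-1}\eta^{-1}q_{\psi^s}\theta .$$
The map $f'$ is a drilling along the chain
$$A-\varphi'\rightsquigarrow (X-\chi)-\psi^s\rightsquigarrow X-\chi\rightsquigarrow X-\varphi^s\rightsquigarrow X-\varphi .$$
The map $f=q_{\psi^s}\theta$ takes the support of $\varphi'_a$ onto that of $\chi_a$, which gives (1). By (Q2) and (Q4),
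$$q_\varphi f'=q_{\varphi^s}\eta^{-1}q_{\psi^s}\theta,\qquad fq_{\varphi'}=q_{\psi^s}\eta q_{\varphi^s}\eta^{-1}\theta .$$
By (Q3), both maps are within $\varepsilon/2$ of $\theta$ if $\|\eta\|$ is small and $s$ is large.
\end{proof}

Next we show that a thin neighborhood of a $k$-dimensional polyhedron can be drilled out in a bounded number of small steps.

\begin{definition}
A body $B'$ is obtained from a body $B$ by a {\it $\delta$-step} if either $B'=h[B]$ for a PL homeomorphism $h$ of $\Sigma$ with $\|h\|<\delta$, or $B'=B-\varphi$ for a system of tunnels whose supports have diameter less than $\delta$.
\end{definition}

In both cases there is a drilling $f:B'\rightsquigarrow B$ with $\|f\|<\delta$.

\begin{lemma}\label{AL2}
Let $A$ be a body and $\lambda:A\to[0,\infty)$ a PL function whose zero set $L$ has dimension at most $k$. Let $L^*\subseteq L$ be a compact subpolyhedron and $\delta>0$. Then for every sufficiently small $t>0$ there is a chain of at most $4(k+1)$ $\delta$-steps leading from $A$ to $\{\lambda\geq t\}$. One of the bodies in this chain is $A\ominus H$, where $H$ is a regular neighborhood of $L^*$ in $A$ lying within $\delta$ of $L^*$.
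\end{lemma}

\begin{proof}
Take a triangulation $T$ of $\Sigma$ of mesh less than $\delta/4$ such that $A$, $L$ and $L^*$ are subcomplexes and $\lambda$ is linear on the simplices of $A$. Let $T'$ be its barycentric subdivision, and let $t$ be smaller than all positive values of $\lambda$ at vertices of $T'$. Form a derived subdivision $T''$ of $T'$ as follows: if a simplex of $T'$ in $A$ meets $L$ but does not lie in $L$, choose its new vertex on the level $\lambda=t$.

For $\tau\in T$ let $H_\tau$ be the star of the barycenter of $\tau$ in $T''$. Then
$$\{\lambda\leq t\}=\bigcup_{\tau\subseteq L}(H_\tau\cap A),$$
and the part $H$ of this union with $\tau\subseteq L^*$ is a regular neighborhood of $L^*$.

The sets $H_\tau$ form the usual handle decomposition associated with $T$ \cite[Chapter 6]{rs}. Two of them meet only if one of the simplices is a face of the other. If $\dim\tau=j$, then $H_\tau\cong I^j\times I^{m-j}$, and the handles of the proper faces of $\tau$ meet $H_\tau$ in $\partial I^j\times I^{m-j}$.

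Remove the sets $H_\tau\cap A$ from $A$, first for $\tau\subseteq L^*$ in order of increasing dimension, and then for the other $\tau\subseteq L$ in the same order. When the turn of $\tau$ comes, all its proper faces have been treated and none of its cofaces has. There are two cases.
\begin{itemize}
\item[1.] $\tau\not\subseteq\partial A$. Then $H_\tau$ lies in the interior of $A$ and meets the boundary of the current body exactly in $\partial I^j\times I^{m-j}$. With an outer collar added, this product is a tunnel whose hole is a thinner copy of $H_\tau$. By Proposition \ref{P1}(1), $H_\tau$ itself is the hole of a tunnel supported arbitrarily close to $H_\tau$.
\item[2.] $\tau\subseteq\partial A$. Then $H_\tau\cap A$ is the product of $I^j$ with a half of $I^{m-j}$, and it is a half-ball in the current body. By Proposition \ref{P1}(3) it is removed by a homeomorphism supported arbitrarily close to it.
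\end{itemize}
Handles of simplices of equal dimension are disjoint. So in each of the two rounds, each of the dimensions $0,\dots,k$ requires at most two $\delta$-steps, one for each case.
\end{proof}

The last lemma of this section describes small tunnels in a body which is close to its own boundary.

\begin{definition}
A body $A$ is {\it $\delta$-thin} if every map $(I^j,\partial I^j)\to(A,\partial A)$ with $0\leq j\leq k$ can be deformed into $\partial A$ through maps of pairs so that the track of every point has diameter less than $\delta$.
\end{definition}

By a {\it $\delta$-family of index $j$} in $A$ we mean finitely many proper $j$-disks $D_a$ together with pairwise disjoint regular neighborhoods $H_a$ of diameter less than $\delta$.

\begin{lemma}\label{AL3}
Let $A$ be $\delta$-thin and let $(D_a,H_a)$ be a $\delta$-family of index $j\leq k$ in $A$.
\begin{enumerate}
\item[(1)] If $j<k$, then there is a drilling $f:A\rightsquigarrow A\ominus\bigcup_aH_a$ with $\|f\|=O(\delta)$.
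\item[(2)] Let $j=k$ and let $(D'_a,H'_a)$ be another $\delta$-family of index $k$. Suppose that $D_a$ is joined to $D'_a$ by a path $w_a$ in $A$ of diameter less than $\delta$, and that the sets $D_a\cup w_a\cup D'_a$ are pairwise disjoint. Then some PL homeomorphism $h$ of $\Sigma$ with $\|h\|=O(\delta)$ takes $A\ominus\bigcup_aH'_a$ onto $A\ominus\bigcup_aH_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{P1}(1), all $H_a$ can be replaced at once by arbitrarily thin regular neighborhoods of the $D_a$, at the cost of a homeomorphism moving points by less than $\delta$. The same is true of the $H'_a$.

\medskip
{\it Claim. There are pairwise disjoint PL $(j+1)$-balls $E_a\subseteq A$ of diameter $O(\delta)$ such that $D_a$ and $E_a\cap\partial A$ are complementary $j$-balls in $\partial E_a$.}

\medskip
Thinness gives, for each $a$, a map of a $(j+1)$-ball into $A$ with image of diameter at most $3\delta$. It takes one hemisphere of the boundary homeomorphically onto $D_a$ and the other into $\partial A$. Using a collar, push everything except the second hemisphere into the interior of $A$. Then put all these maps in general position, keeping the disks $D_a$ fixed.

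Since $2j<m-1$, the second hemispheres become disjointly embedded in $\partial A$. Since $2j+1<m$, no double point lies on any of the disks $D_a$. If $2j+2<m$, there are no double points at all.

If $2j+2=m$, there are finitely many transverse double points in the interiors of the balls. We need this case only for $j\geq 1$. At each double point choose one of the two sheets. In the corresponding ball, join the point to the interior of the first hemisphere by an arc in general position. These arcs can be chosen pairwise disjoint and free of other double points. Now push the other sheet along the arc and off the edge of the ball. This is the usual piping move; it removes the double point and creates no new ones. Each ball is changed only near arcs of diameter $O(\delta)$ which start on that ball, so its diameter remains $O(\delta)$. The claim is proved.

\medskip
(1) Thin regular neighborhoods $Q_a$ of the $E_a$ are pairwise disjoint half-balls of diameter $O(\delta)$, and we may suppose that $H_a$ lies inside $Q_a$.

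Identify the interior of $Q_a$ in $A$ with $\mathbb{R}^{j+1}_+\times\mathbb{R}^{m-j-1}$, where $\mathbb{R}^{j+1}_+$ is a half-space. The set $\{1\leq|x|\leq 2,\ |y|\leq 1\}$ is the hole of a tunnel $\psi_a$ of index $j$ in $A$. The set $\{|x|\leq 1,\ |y|\leq 1\}$ is the hole of a tunnel $\chi_a$ of index $j+1\leq k$ in $A-\psi_a$. The union of these two holes is a half-ball. We obtain drillings
$$A\rightsquigarrow (A-\psi)-\chi\rightsquigarrow A-\psi\rightsquigarrow A\ominus\bigcup_aH_a .$$
The first is given by Proposition \ref{P1}(3), the second is $q_\chi$, and the third is given by Proposition \ref{P1}(1,2). All three can be supported in small disjoint neighborhoods of the $Q_a$. Hence their composition moves points by $O(\delta)$.

\medskip
(2) If $k=0$, push the paths $w_a$ into the interior of $A$. They have disjoint connected open neighborhoods of diameter $O(\delta)$. Within each of these, move $D'_a$ to $D_a$ and apply Proposition \ref{P1}(1).

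Let $k\geq 1$. After an arbitrarily small move of the second family all the disks are disjoint. Apply the claim to both families together, obtaining pairwise disjoint balls $E_a$ and $E'_a$.

There is a path in $A$ of diameter $O(\delta)$ from $\partial D_a$ to $\partial D'_a$. By thinness there is such a path in $\partial A$. The balls meet $\partial A$ in dimension $k$, and $\dim\partial A\geq k+2\geq 3$. So these paths can be made pairwise disjoint arcs $v_a\subseteq\partial A$ which meet the balls only at their endpoints.

Both $E_a\cup v_a\cup E'_a$ and its intersection with $\partial A$ are collapsible. Thus thin regular neighborhoods of these sets are pairwise disjoint half-balls $Q_a$ of diameter $O(\delta)$, with $D_a$ and $D'_a$ inside $Q_a$. It remains to apply Proposition \ref{P1}(1,2) in each $Q_a$.
\end{proof}

\section{Absorbing tunnels into the constructions}\label{B}

We first bring the three constructions to a common form, in which the removed parts can be made as thin as we like.

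Call a cell (a cube or a simplex) of $N_i$ {\it kept} if its dimension is at most $n$ in (M) and (L), and at least $m-n$ in (B). Let $\lambda_i:N_i\to[0,1]$ be linear on the simplices of the barycentric subdivision of $N_i$, equal to $1$ at the barycenters of kept cells and to $0$ at the other barycenters. Put
$$P_i=\lambda_i^{-1}(1),\qquad L_i=\lambda_i^{-1}(0).$$
Then $P_i$ is the $n$-dimensional skeleton used in Definition \ref{D1}, and $\dim L_i=k$.

In the {\it adjusted construction} we choose at step $i$ a number $t_i\in(0,1/2]$ and move the subdivision points as follows.
\begin{itemize}
\item In (M) the cells are products of intervals and points of a partition of $[0,1]$. In each interval take the concentric subinterval of relative length $t_i$ and cut it into $p_i-2$ equal parts. Together with the two end pieces this gives $p_i$ parts.
\item In (L) and (B) the first subdivision remains barycentric. In the second one, the new vertex of every simplex on which $\lambda_i$ is not constant is placed on the level $\lambda_i=t_i$.
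\end{itemize}
As before, $N_{i+1}$ is the union of the new $m$-cells which meet $P_i$. In all three cases
$$N_{i+1}=\{x\in N_i:\lambda_i(x)\geq t_i\}.$$
To see this in (M), identify an $m$-cell with $I^m$ and note that $\lambda_i(x)$ is the $(n+1)$-st smallest of the numbers $|x_1|,\dots,|x_m|$. Thus $N_{i+1}$ is a derived neighborhood of $P_i$ in $N_i$, and hence a body.

Whatever the $t_i$ are, the mesh $\mu_i$ of $N_i$ tends to zero. Indeed, in the affine structure of the initial cells each step multiplies it by at most $1/2$ in (M) and by at most $m/(m+1)$ in (L) and (B).

\begin{proposition}\label{BP1}
For every sequence $(t_i)$ some homeomorphism of $\Sigma$ takes the result of the original construction onto the result of the adjusted one.
\end{proposition}

\begin{proof}
In (M) let $u$ be the increasing homeomorphism of $[0,1]$ which matches the corresponding partition points, and restrict $u\times\dots\times u$ to $\partial[0,1]^{m+1}$.

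In (L) and (B) subdivide the whole of $\Sigma$ twice at every step, using barycenters outside $N_i$. The original and the adjusted triangulations after $i$ steps are related by a natural simplicial isomorphism $g_i$, which matches the two versions of $N_i$. If $\tau$ is a simplex of the $i$-th triangulation, then $g_l[\tau]=g_i[\tau]$ for all $l\geq i$. Both meshes tend to zero, so the $g_i$ and their inverses converge uniformly. The limit is the required homeomorphism.
\end{proof}

A {\it stage} is a body $N_i$ of an adjusted construction, together with the choices $t_0,\dots,t_{i-1}$ which led to it. A {\it later stage} is obtained by making finitely many further choices.

\begin{definition}
A stage $N_i$ is {\it $\delta$-fine} if
\begin{enumerate}
\item[(F1)] it is $\delta$-thin;
\item[(F2)] every point of $N_i$ is joined, by a path in $N_i$ of diameter less than $\delta$, to a proper $k$-disk of diameter less than $\delta$ contained in $L_i$.
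\end{enumerate}
\end{definition}

\begin{lemma}\label{BL1}
For every stage $A$ and every $\delta>0$ there are a strictly later $\delta$-fine stage $A'$ and a drilling $c:A'\rightsquigarrow A$ with $\|c\|<\delta$.
\end{lemma}

\begin{proof}
By Lemma \ref{AL2}, a small choice of $t_i$ provides a drilling $N_{i+1}\rightsquigarrow N_i$ as close to the identity as we wish. So we can make any number of steps while keeping the composition within $\delta$ of the identity. It remains to check that $N_{i+1}$ is always $O(\mu_i)$-fine.

(F1). Consider a map $(I^j,\partial I^j)\to(N_{i+1},\partial N_{i+1})$ with $j\leq k$. We have $(j-1)+n<m-1$ and $j+n<m$. So an arbitrarily small homotopy of pairs moves the map off $P_i$.

Every simplex of the barycentric subdivision of $N_i$ is the join of its parts in $P_i$ and in $L_i$. Sliding along the join segments deforms $N_{i+1}\setminus P_i$ into the level $\{\lambda_i=t_i\}$, keeping this level fixed. No point leaves its simplex. Hence the tracks have diameter at most $\mu_i$, and points of
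$$\partial N_{i+1}=(N_{i+1}\cap\partial N_i)\cup\{\lambda_i=t_i\}$$
stay in this set.

(F2) for (M) and (L). By the case $j=0$ above, it suffices to consider a point of $\partial N_{i+1}$. It lies in an $(m-1)$-cell of $\partial N_{i+1}$; let $\alpha$ be an $n$-face of this cell. In the barycentric subdivision of $N_{i+1}$ take the subcomplex $D$ spanned by the barycenters of the cells which properly contain $\alpha$. These cells are not kept, so $D\subseteq L_{i+1}$. The complex $D$ is a copy of the link of the boundary cell $\alpha$ in the manifold $N_{i+1}$, and $D\cap\partial N_{i+1}$ corresponds to the link in the boundary. Thus $D$ is a proper disk of dimension $m-n-1=k$. Both $D$ and the given point lie in the star of $\alpha$, which is path connected and has diameter at most $2\mu_i$.

(F2) for (B). A point of $N_{i+1}$ lies in an $m$-simplex $\tau$ of $N_i$. The segment joining it to the barycenter $b$ of $\tau$ lies in $N_{i+1}$, because $\lambda_i$ is linear on it and $\lambda_i(b)=1$. In the barycentric subdivision of $\tau$ take a full flag of simplices which starts with $b$ and an edge from $b$ to a vertex of $\tau$. This flag determines an $m$-simplex of $N_{i+1}$ with vertex $b$ whose opposite face lies on the level $\lambda_i=t_i$. Let $\beta$ be a $k$-face of that opposite face. The cone $D=b*\partial\beta$ lies in the $k$-skeleton of $N_{i+1}$, which is $L_{i+1}$. The points of $D\setminus\partial\beta$ are interior to $\tau$ and satisfy $\lambda_i>t_i$, while $\partial\beta\subseteq\partial N_{i+1}$. So $D$ is a proper $k$-disk contained in $\tau$.
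\end{proof}

\begin{lemma}\label{BL2}
Let $A$ be a stage and $f:A\rightsquigarrow B$ a drilling with $\|f\|<\delta$. Let $B'$ be obtained from $B$ by a $\delta$-step. Then there are a later stage $A'$ and a drilling $g:A'\rightsquigarrow B'$ with $\|g\|=O(\delta)$.
\end{lemma}

\begin{proof}
If the step is a homeomorphism $h$, take $A'=A$ and $g=hf$. So let $B'=B-\varphi$, where $\varphi=(\varphi_a)$ is a system of index $j$.

Choose open neighborhoods $U_a$ of the supports, of diameter less than $\delta$ and with disjoint closures. Choose $\gamma\in(0,\delta)$ such that the distances between the compact sets $f^{-1}[\overline{U_a}]$ exceed $10\gamma$. By Lemma \ref{BL1} there are a later $\gamma$-fine stage $A_1=N_i$ and a drilling $c:A_1\rightsquigarrow A$ with $\|c\|<\gamma$. Then $\|fc\|<2\delta$. The sets $V_a=(fc)^{-1}[U_a]$ have diameter less than $5\delta$, and the distances between them exceed $8\gamma$.

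Apply Lemma \ref{AL1} to $fc$ with $\varepsilon=\delta$. We get a system $\varphi'$ in $A_1$, with $\varphi'_a$ supported in $V_a$, and a drilling $f':A_1-\varphi'\rightsquigarrow B'$ such that
$$\|f'\|\leq\|q_\varphi\|+\delta+\|fc\|+\|q_{\varphi'}\|<9\delta .$$
The cores $D_a$ and the holes $H_a$ of $\varphi'$ form a $5\delta$-family in the $5\delta$-thin body $A_1$. It suffices to find a later stage $A'$ and a drilling $A'\rightsquigarrow A_1-\varphi'$ which moves points by $O(\delta)$.

\begin{itemize}
\item[1.] If $j<k$, take $A'=A_1$ and use Lemma \ref{AL3}(1).

\item[2.] Let $j=k$. By (F2) there are proper $k$-disks $D'_a\subseteq L_i$ of diameter less than $\gamma$, joined to the $D_a$ by paths $w_a$ of diameter less than $\gamma$. The set $D_a\cup w_a\cup D'_a$ lies within $2\gamma$ of $V_a$, so these sets are more than $4\gamma$ apart.

Apply Lemma \ref{AL2} to $\lambda_i$, with $L^*=\bigcup_aD'_a$ and with $\gamma$ in place of $\delta$. For small $t_i$ it gives a drilling from the next stage $A'=N_{i+1}$ to $A_1\ominus\bigcup_aH'_a$ which moves points by $O(\gamma)$. Here $H'_a$ is a regular neighborhood of $D'_a$ lying within $\gamma$ of it, so $(D'_a,H'_a)$ is a $5\delta$-family. Compose this drilling with the homeomorphism given by Lemma \ref{AL3}(2). \qedhere
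\end{itemize}
\end{proof}

\begin{theorem}\label{BT1}
Let $A$ be a stage, let $f:A\rightsquigarrow X$ and $c:Y\rightsquigarrow X$ be drillings, and let $\varepsilon>0$. Then there are a strictly later stage $A'$ and a drilling $g:A'\rightsquigarrow Y$ with $d(cg,f)<\varepsilon$.
\end{theorem}

\begin{proof}
By Lemma \ref{BL1} and uniform continuity, any later stage with this property can be replaced by a strictly later one.

Suppose the theorem holds for $c_1$ and $c_2$, and $c=c_1c_2$. Find first $g_1$ with $c_1g_1$ close to $f$, and then $g$ with $c_2g$ so close to $g_1$ that $c_1c_2g$ is close to $f$. Hence we may suppose that $c$ is elementary. If it is a homeomorphism, take $g=c^{-1}f$.

Let $Y=X-\varphi$ and $c=q_\varphi$. By Lemma \ref{AL1} there are a tunnel $\psi$ in $A$ and a drilling $f':A-\psi\rightsquigarrow Y$ with $d(cf',fq_\psi)<\varepsilon/2$. It is enough to find a later stage $A'$ and a drilling $h:A'\rightsquigarrow A-\psi$ with $\|q_\psi h\|$ arbitrarily small. Then $g=f'h$ is as required.

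Define a PL function $\lambda$ on $A$ by $\lambda(\psi(x,y))=|y|$ on the support of $\psi$, and $\lambda=2$ elsewhere. Its zero set is the core of $\psi$, and $\{\lambda\geq 2^{-s}\}=A-\psi^s$.

Fix $\delta>0$. By Lemma \ref{AL2} and (Q3) we can choose $s$ such that $\|q_{\psi^s}\|<\delta$ and $A-\psi^s$ is obtained from $A$ by at most $4(k+1)$ $\delta$-steps. Start with the identity $A\rightsquigarrow A$ and apply Lemma \ref{BL2} to these steps one after another. Each application multiplies the bound by a constant depending only on $m$, and the number of applications is at most $4(k+1)$. We obtain a later stage $A'$ and a drilling $e:A'\rightsquigarrow A-\psi^s$ with $\|e\|=O(\delta)$.

Put $h=(\theta^s_\psi)^{-1}e$. By (Q2) we have $q_\psi h=q_{\psi^s}e$, so $\|q_\psi h\|=O(\delta)$.
\end{proof}

\section{Uniqueness of Menger compacta}\label{C}

\begin{theorem}\label{CT1}
Let $n<m\leq 2n$. Let $K$ and $K'$ be the results of any two of the constructions (M), (L), (B), possibly of the same type, started from bodies $N_0$ and $N'_0$ in $\Sigma$. If there is a drilling $N'_0\rightsquigarrow N_0$, then some homeomorphism of $\Sigma$ takes $K'$ onto $K$.
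\end{theorem}

\begin{proof}
We build bodies $X_s$ and drillings $f_s:X_{s+1}\rightsquigarrow X_s$. The bodies $X_0,X_2,\dots$ will be successively later stages of the first construction, and $X_1,X_3,\dots$ of the second.

Put $X_0=N_0$ and $X_1=N'_0$, and let $f_0$ be the given drilling. Suppose $f_s$ is defined. Apply Theorem \ref{BT1} with $A=X=X_s$, $f=\mathrm{id}$ and $c=f_s$. It gives a stage $X_{s+2}$ strictly later than $X_s$ and a drilling $f_{s+1}:X_{s+2}\rightsquigarrow X_{s+1}$ with $\|f_sf_{s+1}\|$ as small as we wish. Using the uniform continuity of $f_{s-1}$, we arrange that
\begin{enumerate}
\item[(1)] $\|f_sf_{s+1}\|<2^{-s}$;
\item[(2)] $d(f_{s-1}f_sf_{s+1},f_{s-1})<2^{-s}$, if $s\geq 1$.
\end{enumerate}

By (1) for $s-1$ we also have $d(f_{s-1}f_sf_{s+1},f_{s+1})<2^{1-s}$. Together with (2) this gives $d(f_{s-1},f_{s+1})<3\cdot 2^{-s}$. Hence the uniform limits $F=\lim f_{2s}$ and $G=\lim f_{2s+1}$ exist. By (1), $FG=GF=\mathrm{id}$, so $F$ is a homeomorphism of $\Sigma$.

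Put $Z=\bigcap_sX_{2s}$ and $Z'=\bigcap_sX_{2s+1}$. If $x\in Z'$, then $f_{2s}(x)\in X_{2s}$ for all $s$. The compact sets $X_{2s}$ decrease, so $F(x)\in Z$. In the same way $G[Z]\subseteq Z'$, and therefore $F[Z']=Z$. Since $Z$ and $Z'$ are results of the two adjusted constructions, Proposition \ref{BP1} completes the proof.
\end{proof}

The first corollary answers Question \ref{Q1}.

\begin{corollary}\label{CC1}
Let $n<m\leq 2n$. The compacta in $S^m$ given by (M), for any sequence $(p_i)$, and by (L) and (B), for any triangulated PL $m$-ball, are all carried onto one another by homeomorphisms of $S^m$.
\end{corollary}

\begin{proof}
By the disc theorem \cite{rs}, any two PL $m$-balls in $S^m$ are related by a PL homeomorphism of $S^m$. Such a homeomorphism is a drilling.
\end{proof}

\begin{corollary}
Let $n<m\leq 2n$ and let $N$ be a compact PL $m$-manifold. Up to homeomorphism, the result of (L) or (B) started from $N$ depends neither on the triangulation nor on the choice between the two constructions. It does not change if $N$ is replaced by $N\ominus H$, where $H$ is a regular neighborhood of a compact subpolyhedron of dimension at most $m-n-1$. In particular, for $N=S^m$ it is $M^m_n$.
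\end{corollary}

\begin{proof}
Take for $\Sigma$ the double of $N$, or $N$ itself if it is closed. Every PL triangulation of $N$ extends to a PL triangulation of $\Sigma$, so the first statement is Theorem \ref{CT1} for the identity drilling. Lemma \ref{AL2} and the uniqueness of regular neighborhoods give a drilling $N\ominus H\rightsquigarrow N$, which proves the second statement. For the last one, remove a regular neighborhood of a point from $S^m$ and use Corollary \ref{CC1}.
\end{proof}

Our argument uses the defining sequences of the compacta, and it does not give an intrinsic characterization like Bestvina's.

\begin{question}
Let $n+3\leq m\leq 2n$. Which general position property singles out $M^m_n$ among the $n$-dimensional, $(n-1)$-connected and locally $(n-1)$-connected compacta that embed in $\mathbb{R}^m$?
\end{question}

\section{Why $m$ matters}

For $m\geq 2n+1$ the space $M^m_n$ does not depend on $m$. In our range it does, so Corollary \ref{CC1} identifies as many of these compacta as possible. We include the standard argument.

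\begin{proposition}
If $n<m\leq 2n$, then $M^m_n$ does not embed in $\mathbb{R}^{m-1}$.
\end{proposition}

\begin{proof}
Let $Y$ be a triod with legs of length $1$. The polyhedron $W=Y^{m-n}\times I^{2n-m}$ has dimension $n$ and embeds in $\mathbb{R}^m$. By \v{S}tan'ko's theorem \cite{stanko} it embeds in $M^m_n$.

Cut the unit disk into three equal sectors. Map each sector into its own leg of $Y$ by the distance from the two radii which bound it. This defines a continuous map $u$ with $u(z)\neq u(-z)$ for $z\neq 0$. The product of $m-n$ copies of $u$ and the identity of $I^{2n-m}$ restricts to a map $S^{m-1}\to W$ which identifies no pair of antipodal points. By the Borsuk--Ulam theorem, $W$ does not embed in $\mathbb{R}^{m-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{anderson} R.D.~Anderson, A characterization of the universal curve and a proof of its homogeneity, {\it Ann. of Math.} 67 (1958) 313--324.

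\bibitem{bestvina} M.~Bestvina, Characterizing $k$-dimensional universal Menger compacta, {\it Mem. Amer. Math. Soc.} 71 (1988), no.~380.

\bibitem{cannon} J.W.~Cannon, A positional characterization of the $(n-1)$-dimensional Sierpi\'nski curve in $S^n$ ($n\neq 4$), {\it Fund. Math.} 79 (1973) 107--112.

\bibitem{chigogidze} A.~Chigogidze, Inverse Spectra, North-Holland, Amsterdam (1996).

\bibitem{engelking} R.~Engelking, Dimension Theory, North-Holland, Amsterdam; PWN, Warsaw (1978).

\bibitem{hudson} J.F.P.~Hudson, Piecewise Linear Topology, Benjamin, New York (1969).

\bibitem{lefschetz} S.~Lefschetz, On compact spaces, {\it Ann. of Math.} 32 (1931) 521--538.

\bibitem{menger} K.~Menger, Allgemeine R\"aume und Cartesische R\"aume. Zweite Mitteilung: \"Uber umfassendste $n$-dimensionale Mengen, {\it Proc. Akad. Wetensch. Amsterdam} 29 (1926) 1125--1128.

\bibitem{mioduszewski} J.~Mioduszewski, Mappings of inverse limits, {\it Colloq. Math.} 10 (1963) 39--44.

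\bibitem{nagorko} A.~Nag\'orko, Compactifications of unstable N\"obeling spaces, arXiv:1712.03181.

\bibitem{ps} A.~Panagiotopoulos, S.~Solecki, A combinatorial model for the Menger curve, arXiv:1803.02516.

\bibitem{rs} C.P.~Rourke, B.J.~Sanderson, Introduction to Piecewise-Linear Topology, Springer, Berlin (1972).

\bibitem{stanko} M.A.~\v{S}tan'ko, Solution of Menger's problem in the class of compacta, {\it Dokl. Akad. Nauk SSSR} 201 (1971) 1299--1302.

\bibitem{whyburn} G.T.~Whyburn, Topological characterization of the Sierpi\'nski curve, {\it Fund. Math.} 45 (1958) 320--324.

\end{thebibliography}

\end{document}
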